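\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{geometry}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\UT}{UT}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\diag}{diag}

\newtheorem{introtheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\Nn}{\mathbb N}
\newcommand{\Zp}{\mathbb Z_p}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\m}{\mathfrak m}
\newcommand{\CA}{\mathcal A}
\newcommand{\CN}{\mathcal N}
\newcommand{\CY}{\mathcal Y}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}

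\title{On verbal width in compact groups over local fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every word has finite width in every topologically finitely generated compact linear group over a local field of positive characteristic. It follows that the finitely generated closed linear groups over a pro-$p$ domain all have this property exactly when the domain has Krull dimension at most one. We also decide whether Jaikin-Zapirain's theorem on words in compact $p$-adic analytic groups extends to analytic groups over local fields of characteristic $p$: it does for finitely generated groups, and it fails in general.
\end{abstract}

\maketitle

\section{Introduction}

A group word $w$ has \emph{finite width} in a group $G$ if every element of the verbal subgroup $w(G)$ is a product of boundedly many values of $w$ and their inverses. For profinite $G$ this says that $w(G)$ is closed. The notion is central to the theorem of Nikolov and Segal \cite{NS} that subgroups of finite index in finitely generated profinite groups are open. A group in which all words have finite width is called \emph{verbally elliptic}.

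Linear algebraic groups over algebraically closed fields are verbally elliptic, by a theorem of Merzlyakov \cite{Mer}. Finitely generated pro-$p$ groups need not be, as shown by Roman'kov \cite{Rom}. Jaikin-Zapirain \cite{Jai} determined the words that have finite width in all finitely generated pro-$p$ groups, and proved that compact $p$-adic analytic groups are verbally elliptic. Other known examples include the Nottingham group (Klopsch) and pro-$p$ completions of finitely generated torsion groups (Mart\'inez); see \cite{Seg} and the recent survey \cite{BM}.

This paper deals with the problem of extending Jaikin-Zapirain's theorem to local fields of characteristic $p$. The problem has two forms. Over $\mathbb Q_p$, compact linear groups and compact analytic groups are the same, and they are finitely generated. Over $\Fp((t))$ a compact linear group need not be analytic, and groups of either kind may be infinitely generated. As far as we know, neither form has been decided. The closest result is Zozaya's theorem \cite{Zoz} on conciseness in compact analytic groups over pro-$p$ domains, which concerns words taking finitely many values. Our main result settles the linear form (Theorem \ref{linear}):

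\begin{introtheorem}\label{A}
Let $F$ be a local field of characteristic $p>0$ and $G$ a topologically finitely generated compact subgroup of $\GL_n(F)$. Then every word has finite width in $G$. Equivalently, all verbal subgroups of $G$ are closed.
\end{introtheorem}

There is no restriction on $p$, on the word, or on the Zariski closure of $G$. As in \cite{Jai} and \cite{Seg}, we look for a large normal subgroup consisting of products of boundedly many values, and pass to the quotient. In the $p$-adic case this subgroup is found by differentiating the word map. That is not possible here, already for the wreath product $\Fp[[t]]\rtimes\overline{\langle 1+t\rangle}$. Instead we evaluate the word along linear recurrent sequences in $G$, and use the shift of these sequences to obtain a finiteness theorem. This handles virtually solvable groups, to which we reduce using Pink's structure theorem \cite{Pink}.

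Recall that a \emph{pro-$p$ domain} is a complete Noetherian local domain with finite residue field of characteristic $p$. Theorem \ref{A} supplies the missing case of the following classification (Corollary \ref{krull}):

\begin{introtheorem}\label{B}
Let $R$ be a pro-$p$ domain. All topologically finitely generated closed subgroups of the groups $\GL_n(R)$ are verbally elliptic if and only if $R$ has Krull dimension at most $1$.
\end{introtheorem}

We then settle the analytic form of the problem (Propositions \ref{analytic} and \ref{counterexample}):

\begin{introtheorem}\label{C}
A topologically finitely generated compact analytic group over a local field of characteristic $p$ is verbally elliptic. On the other hand, over every infinite pro-$p$ domain of characteristic $p$ there is a compact analytic group of dimension $2$ in which the commutator word has infinite width.
\end{introtheorem}

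\subsection{Structure of the paper}
Section \ref{prelim} fixes notation and lists the results we quote. Section \ref{sequences} contains the finiteness theorem for sequences. We use it in Section \ref{polynomial} to bound the subgroup generated by the image of a polynomial map, and again in Section \ref{solvable} to treat virtually solvable groups. Theorems \ref{A} and \ref{B} are proved in Section \ref{general}, and Theorem \ref{C} in Section \ref{analytic-section}.

\section{Preliminaries}\label{prelim}

We write $x^y=y^{-1}xy$ and $[x,y]=x^{-1}x^y$. In a topological group, generation is topological unless stated otherwise, and $[X,Y]$ and $H'$ denote closed subgroups. The exception is $w(G)$, the abstract subgroup generated by the set $G_w$ of values of $w$.

A set is \emph{$X$-bounded} if, for some $r$, each of its elements is a product of at most $r$ elements of $X\cup X^{-1}$. We write \emph{$w$-bounded} for $G_w$-bounded. Finite width passes to quotients. It passes from $G/N$ to $G$ whenever $N\cap w(G)$ is $w$-bounded, for instance finite. For the equivalence of finite width with closedness of $w(G)$ in a profinite group, see \cite[Chapter 4]{Seg}.

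\begin{fact}[Jaikin-Zapirain \cite{Jai}]\label{jaikin}
Compact $p$-adic analytic groups are verbally elliptic.
\end{fact}

\begin{fact}[Serre; see {\cite[Chapter 1]{DDMS}}]\label{serre}
If a pro-$p$ group $P$ is generated by $a_1,\dots,a_r$, then every element of $P'$ has the form $[x_1,a_1]\cdots[x_r,a_r]$ with $x_i\in P$.
\end{fact}

In particular, if $P\le G$ and the $a_i$ lie in $w(G)$, then $P'$ is $w$-bounded.

A profinite group has \emph{finite rank} if its closed subgroups have a bounded number of generators. This property passes to closed subgroups, quotients and extensions, and holds for finitely generated nilpotent pro-$p$ groups. A finitely generated nilpotent pro-$p$ group of finite exponent is finite.

\subsection{Compact linear groups}
Throughout, $F$ is a local field of characteristic $p$ and $\m$ is the maximal ideal of its valuation ring. The group $1+\m$ is pro-$p$ and torsion-free. When studying a linear group we freely replace $F$ by a finite extension.

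A compact subgroup of $\GL_n(F)$ has an open normal pro-$p$ subgroup. A matrix is unipotent if and only if its order is a power of $p$. By Kolchin's theorem, a group $U$ of unipotent matrices is conjugate to a subgroup of the unitriangular group $\UT_n(F)$. So $U$ is nilpotent of finite exponent, and the non-unital $F$-algebra $J(U)$ generated by $U-1$ satisfies $J(U)^n=0$.

\begin{fact}[Pink, Riehm]\label{pink}
Let $G\le\GL_n(F)$ be compact and finitely generated. There is a closed solvable normal subgroup $S$ such that $G/S$ has an open subgroup $D_1\times\dots\times D_r$, $r\ge0$, of the following kind. Each $D_i$ is the image, in the adjoint group, of a compact open subgroup of a simply connected absolutely almost simple group over a local field. Every non-trivial closed normal subgroup of $D_i$ is open.
\end{fact}

The decomposition is \cite[Corollary 0.5]{Pink}; the abelian section of finite exponent that appears there is finite when $G$ is finitely generated. The last assertion is from \cite{Riehm}. See also \cite[\S4.2]{CS}.

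\begin{corollary}\label{law}
In this situation, if $K$ is a closed normal subgroup and $G/K$ satisfies a non-trivial law, then $KS$ is open in $G$.
\end{corollary}

\begin{proof}
Each $D_i$ is Zariski dense in a simple algebraic group, so it satisfies no law. Hence it meets $KS/S$ non-trivially, and so in an open subgroup.
\end{proof}

The next lemma is the source of our finiteness statements.

\begin{lemma}\label{lattice}
Let $z$ be a diagonalizable endomorphism of a finite dimensional $F$-space $V$, with eigenvalues in $\m\setminus\{0\}$. If $L\le V$ is a compact subgroup and $zL\subseteq L$, then $L/zL$ is finite.
\end{lemma}

\begin{proof}
The field $F$ is finite over $\Fp((\lambda))$ for each eigenvalue $\lambda$, so $V$ is finite dimensional over $\Fp((z))$. Thus the compact $\Fp[[z]]$-submodule $L$ is finitely generated.
\end{proof}

\section{Exponential sequences}\label{sequences}

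In this section we study commutators with a semisimple element, and then take this element to be the shift operator on a group of sequences.

Call $a\in\GL_n(F)$ \emph{admissible} if it is diagonalizable with eigenvalues in $1+\m$. Then $a$ generates a pro-$p$ group, so $a^{-1}$ is a limit of positive powers of $a$. Conjugation by $a$ is an admissible operator on every invariant subquotient of the vector space $M_n(F)$. We denote by $\sigma$ the operator $x\mapsto x^a-x$.

\begin{lemma}\label{semisimple}
Let $J\subseteq M_n(F)$ be a nilpotent subalgebra normalized by an admissible element $a$, and put $V_i=J^i/J^{i+1}$. If $u\in1+J^i$ and $au$ is semisimple, then the class $\bar u$ of $u-1$ lies in $\sigma V_i$. Every semisimple element of $a(1+J)$ is conjugate to $a$ under $1+J$.
\end{lemma}

\begin{proof}
Conjugating $au$ by $v\in1+J^i$ replaces $\bar u$ by $\bar u-\sigma\bar v$. As $V_i=\ker\sigma\oplus\sigma V_i$, it suffices to show that $\bar u=0$ when $\sigma\bar u=0$. Let $T$ be the Zariski closure of $\langle a\rangle$. The image of $au$ in the algebraic group $T(1+J^i)/(1+J^{i+1})=T\ltimes V_i$ is semisimple, and its unipotent part is $\bar u$. So $\bar u=0$. The last statement follows by induction on $i$.
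\end{proof}

\begin{lemma}\label{orbits}
Let $Y\le\GL_n(F)$ be a compact group normalized by an admissible element $a$, and assume that $N=[Y,a]$ is unipotent. Then:
\begin{enumerate}
\item $C_Y(a)N$ has finite index in $Y$.
\item $N/[N,a]N'$ is finite.
\item If the $\langle a\rangle$-conjugates of a set generate $N$, then so do the $\langle a\rangle$-conjugates of a finite subset of it.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $N$ is normalized by $Y$ and $a$. Put $J=J(N)$ and $N_i=N\cap(1+J^i)$, and let $L_i$ be the image of $N_i$ in $V_i=J^i/J^{i+1}$. Let $\Omega=\{a^y:y\in Y\}\subseteq aN$. We construct finite sets $\Omega_i\subseteq\Omega$ such that every element of $\Omega$ is $N$-conjugate to an element of $\Omega_iN_i$, starting with $\Omega_1=\{a\}$.

Let $b\in\Omega_i$. It is admissible, and acts on $V_i$ as $a$ does. If $bu\in\Omega$ and $u\in N_i$, then $\bar u\in L_i\cap\sigma V_i$ by Lemma \ref{semisimple}. Conjugation by $N_i$ changes $\bar u$ by an arbitrary element of $\sigma L_i$. By Lemma \ref{lattice}, applied to $\sigma$ on $\sigma V_i$, the group $(L_i\cap\sigma V_i)/\sigma L_i$ is finite. Choosing one element $bu\in\Omega$ for each $b$ and each class that occurs, we obtain $\Omega_{i+1}$.

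Since $N_n=1$, there are finitely many $N$-orbits in $\Omega$. So $Y=\bigcup_{j\le r}C_Y(a)y_jN$ for some $y_1,\dots,y_r$, which gives (1). For $c\in C_Y(a)$ and $u\in N$ we have $[a,cy_ju]=[a,u][a,y_j]^u$. Hence the torsion abelian group $N/[N,a]N'$ is generated by the $[a,y_j]$, proving (2). For (3), take a finite subset generating this finite group. By Nakayama's lemma it generates the Frattini quotient of $N$ as a compact $\Fp[[\sigma]]$-module, so its conjugates generate $N$.
\end{proof}

\begin{definition}
A sequence $y:\Nn\to M_n(F)$, where $0\in\Nn$, is \emph{exponential with exponents in} a finite set $\Lambda\subseteq1+\m$ if
\[
y(k)=\sum_{\lambda\in\Lambda}\lambda^ky_\lambda\qquad\text{for some }y_\lambda\in M_n(F).
\]
The coefficients are unique. The coefficient of $1^k$ is the \emph{constant term}, denoted $\eps(y)$. We call $\Lambda$ \emph{non-resonant} if no non-empty product of elements of $\Lambda\setminus\{1\}$, with repetitions allowed, equals $1$.
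\end{definition}

If $\Lambda$ is non-resonant, so is every finite subset of the monoid it generates, and $\eps$ is a ring homomorphism on the sequences with exponents in that monoid.

\begin{proposition}\label{finiteness}
Let $H\le\GL_n(F)$ be compact and $U$ a closed unipotent normal subgroup. Let $\CY$ be a set of exponential sequences with values in $H$, each constant modulo $U$, and all with exponents in the same finite set $\Lambda$. Let $M$ be the closed normal subgroup of $H$ generated by the elements $y(0)^{-1}y(k)$, for $y\in\CY$ and $k\in\Nn$.
\begin{enumerate}
\item There are finitely many pairs $(y_i,h_i)\in\CY\times H$ such that $M$ is generated, as a closed subgroup, by the elements $(y_i(0)^{-1}y_i(k))^{h_i}$, $k\in\Nn$.
\item If $\Lambda$ is non-resonant, then $\eps(\CY)$ generates a compact subgroup $D$ of $\GL_n(F)$. If $D$ has finite rank, so does the subgroup of $H/M$ generated by the $y(0)$, $y\in\CY$.
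\end{enumerate}
\end{proposition}

\begin{proof}
Let $B$ be the $F$-span of $H$ and $I=BJ(U)$, a nilpotent ideal of $B$. Every $y\in\CY$ is constant modulo $I$, so $y_\lambda\in I$ for $\lambda\ne1$. Hence $\CY$ lies in the finite dimensional algebra $\CA$ spanned by the sequences
\[
k\mapsto(\lambda_1\cdots\lambda_j)^kx\qquad(j\ge0,\ \lambda_i\in\Lambda,\ x\in I^j),
\]
where $I^0=B$. The shift $y^\alpha(k)=y(k+1)$ is an admissible automorphism of $\CA$.

The elements of $\CA$ that take values in $H$ and are constant modulo $U$ form a group; inverses exist because $y(0)^{-1}y$ has finite order. This group is compact, since finitely many evaluations embed $\CA$ linearly in a power of $M_n(F)$. Let $Y$ be its closed subgroup generated by $\CY$ and all its shifts. We embed $Y$ in $\GL(\CA)$ by left multiplication, so that $\alpha$ is induced by an admissible element normalizing $Y$. The group $N=[Y,\alpha]$ consists of $U$-valued sequences, so it is unipotent and Lemma \ref{orbits} applies. Note that $N$ is generated by the shifts of the sequences $(y^{-1}y^\alpha)^z$, for $y\in\CY$ and $z\in Y$. So evaluation at $0$ maps $N$ into $M$.

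(1) We may assume that $\CY$ is closed under conjugation by $H$. Then $N$ maps onto $M$. By Lemma \ref{orbits}(3), there are finitely many pairs $(y_i,z_i)\in\CY\times Y$ such that the elements $(y_i(k)^{-1}y_i(k+1))^{z_i(k)}$ generate $M$. We have $z_i(k)\in z_i(0)M$, so modulo $M'$ we can replace $z_i(k)$ by $h_i=z_i(0)$. A set generating the pro-$p$ group $M$ modulo $M'$ generates $M$.

(2) The map $\eps$ is a continuous shift-invariant homomorphism, so $D=\eps(Y)$ is compact. The group $C_Y(\alpha)$ consists of constant sequences, on which $\eps$ agrees with evaluation at $0$. By Lemma \ref{orbits}(1), the image of $Y$ in $H/M$ therefore has an open subgroup which is a quotient of a closed subgroup of $D$.
\end{proof}

\section{Polynomial maps between unipotent groups}\label{polynomial}

In this section $U\le\GL_n(F)$ is a compact unipotent group, normalized by an admissible element $a$ such that $U/[U,a]U'$ is finite. A map between groups of matrices is \emph{polynomial} if it is given by polynomials over $F$ in the entries. On a unipotent group, inversion is polynomial. We begin with multilinear maps.

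\begin{lemma}\label{multilinear}
Let $Z$ be a compact unipotent group and $\bar Z$ a continuous abelian quotient. Let $\mu:U^l\to Z$ be a polynomial map such that the induced map $\bar\mu:U^l\to\bar Z$ is a homomorphism in each variable. Then the closed subgroup generated by $\bar\mu(U^l)$ is $\bar\mu(U^l)$-bounded.
\end{lemma}

\begin{proof}
We use induction on $l$. For $l=0$ the subgroup is finite. Let $l\ge1$. The sequences
\[
k\mapsto\mu(u_1^{a^k},u_2,\dots,u_l)
\]
are exponential, with exponents in a finite set independent of the $u_i$. Apply Proposition \ref{finiteness}(1), with $Z$ as both the compact group and its unipotent subgroup. We obtain $v_1,\dots,v_r\in U^{l-1}$ such that all elements $\bar\mu([u,a],v)$ lie in
\[
B=\bar\mu(U,v_1)\cdots\bar\mu(U,v_r).
\]
Each factor is a closed subgroup consisting of values of $\bar\mu$. So $B$ is a closed $\bar\mu(U^l)$-bounded subgroup, and it contains $\bar\mu([U,a]U',U^{l-1})$. The subgroup generated by $\bar\mu(U^l)$ is thus the product of $B$ and the subgroups generated by $\bar\mu(x,U^{l-1})$, where $x$ runs over a finite transversal of $[U,a]U'$. The induction hypothesis applies to these.
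\end{proof}

\begin{proposition}\label{bounded}
Let $\phi_1,\dots,\phi_s$ be polynomial maps from $U$ to a compact unipotent group, and let $X=\bigcup_i\phi_i(U)$. Then the closed subgroup generated by $X$ is $X$-bounded.
\end{proposition}

\begin{proof}
Let $Z$ be the target group and $J=J(Z)$. Let $P_e$ be the space of polynomial functions $U\to F$ of degree at most $e$, and let $d$ bound the degrees of the $\phi_i$. Then $\CN=\sum_{j\ge1}P_{jd}J^j$ is a finite dimensional nilpotent algebra of functions on $U$, and $\phi_i\in1+\CN$. The group $U$ acts on $\CN$ by $\psi^u(x)=\psi(ux)$. The group $(1+\CN)\rtimes U$ acts faithfully and linearly on $(F+\CN)\oplus F^n$, and its exponent is a power of $p$. So it is nilpotent.

Let $E$ be its abstract subgroup generated by $U$ and the $\phi_i$. Let $Q_1$ be the abstract subgroup generated by the $\phi_i^u$, and put $Q_{j+1}=[Q_j,E]$, again abstractly. Then $Q_j/Q_{j+1}$ is generated by the left-normed commutators
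\[
[\phi_i,e_2,\dots,e_j],\qquad e_2,\dots,e_j\in U\cup\{\phi_1,\dots,\phi_s\},
\]
and modulo $Q_{j+1}$ these are multiplicative in each entry.

Evaluation at $1\in U$ is a homomorphism $Q_1\to Z$. Let $X_j$ be the closure of the image of $Q_j$. Then $X_1$ is the closed subgroup generated by $X$, the quotients $X_j/X_{j+1}$ are abelian, and $X_j=1$ for large $j$. In the commutator above, fix which entries are to lie in $U$, and fix the remaining entries; there are finitely many ways to do so. Evaluating at $1$ gives a map $\mu:U^l\to X_j$. It is a fixed product of maps $\phi_i(\omega(u_1,\dots,u_l))^{\pm1}$, with each $\omega$ a group word. So $\mu$ is polynomial and has $X$-bounded image. By Lemma \ref{multilinear}, $X_j$ is $X$-bounded modulo $X_{j+1}$. The result follows.
\end{proof}

\section{Virtually solvable groups}\label{solvable}

In this section $G\le\GL_n(F)$ is compact, finitely generated and virtually solvable. By the Lie--Kolchin theorem we may assume that $G$ has an open normal pro-$p$ subgroup $G_0$ of upper triangular matrices. Let $\pi(g)=\diag(\pi_1(g),\dots,\pi_n(g))$ be the diagonal part of $g\in G_0$. Then $\pi(G_0)$ is a free $\Zp$-module of finite rank. The kernel $U$ of $\pi$ is the set of unipotent elements of $G_0$, so it is normal in $G$. Put $J=J(U)$.

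Call $b\in G_0$ \emph{regular} if $\pi_i(b)=\pi_j(b)$ only when $\pi_i=\pi_j$. If $b$ is regular and diagonal, every element of $\pi(G_0)$ is a polynomial in $b$. In that case:
\begin{equation}\label{centralizer}
\begin{minipage}{0.85\textwidth}
an upper triangular matrix which commutes with $b$, and whose diagonal part lies in $\pi(G_0)$, commutes with $\pi(G_0)$. Such matrices form a nilpotent group.
\end{minipage}
\end{equation}

\begin{lemma}\label{torus}
After a conjugation, $G_0$ contains a group $A$ of diagonal matrices and a regular element $a\in A$ such that:
\begin{enumerate}
\item $AU$ is normal in $G$;
\item $A[G_0,a]$ has finite index in $G$;
\item $U/[U,a]U'$ is finite.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\pi_i\ne\pi_j$, the kernel of $\pi_i/\pi_j$ has infinite index, so it is nowhere dense. Hence there is a regular element $b$. Replacing $b$ by a $p$-power and conjugating by a unitriangular matrix, we may assume that $b$ is diagonal.

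Let $C=C_{G_0}(b)$. By Lemma \ref{orbits}(1), $\pi(C)$ is open in $\pi(G_0)$. By \eqref{centralizer}, $c^{p^n}=\pi(c)^{p^n}$ for $c\in C$. So $A=\pi(G_0)^q$ lies in $G_0$ for some power $q$ of $p$, and (1) holds because $AU/U$ is characteristic in $G_0/U$. Put $a=b^q$ and $N=[G_0,a]\le U$.

By Lemma \ref{orbits}(1) and \eqref{centralizer}, the finitely generated group $G_0/N$ is virtually nilpotent. So it has finite rank, and $U/N$ is finite. This gives (2) and, with Lemma \ref{orbits}(2), also (3).
\end{proof}

Fix such $A$ and $a$. A coset of $U$ in $G$ need not contain an element normalizing $A$. The next lemma provides a substitute: it contains a sequence whose constant term does.

\begin{lemma}\label{straighten}
There is a non-resonant set $\Lambda$ with the following property. For every $g\in G$ there is a sequence $\hat g:\Nn\to Ug$, exponential with exponents in $\Lambda$, such that $\hat g(0)=g$ and $\eps(\hat g)$ is an element of $(1+J)g$ normalizing $A$.
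\end{lemma}

\begin{proof}
Let $\tau(z)=aza^{-1}$. Choose a basis $(e_\nu)$ of $J$ and positive integers $d_\nu$ such that $\tau e_\nu=\lambda_\nu e_\nu$, and $J^i$ is spanned by the $e_\nu$ with $d_\nu\ge i$.

We first find $f\in\Fp[X]$ such that $f(1)=1$ and
\begin{equation}\label{nonres}
\text{no non-empty product of elements $f(\lambda_\nu)$ with $\lambda_\nu\ne1$ equals $1$.}
\end{equation}
If $\lambda_\nu\ne1$, then $\lambda_\nu$ is transcendental over $\Fp$, so there is a Krull valuation $v_\nu$ of $F$ with $v_\nu(\lambda_\nu)<0$. Take $f$ irreducible, vanishing neither at $1$ nor at the residue of any $v_\nu$-integral $\lambda_\kappa$. This excludes only finitely many irreducible polynomials. Scale $f$ so that $f(1)=1$. Then $v_\nu(f(\lambda_\kappa))\le0$ for all $\kappa$, with strict inequality for $\kappa=\nu$. This proves \eqref{nonres}.

Write $f=1+\sum_{j\ge1}c_j(X^j-1)$ with $0\le c_j<p$, and define $\delta:1+J\to1+J$ by
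\[
\delta(y)=\Big(\prod_j\big(a^jya^{-j}y^{-1}\big)^{c_j}\Big)\,y,
\]
the product being taken in increasing order of $j$. Then
\begin{equation}\label{delta}
\delta(1+z)=1+f(\tau)z+R(z),
\end{equation}
where $R(z)$ is a linear combination of products of at least two of the $\tau^jz$, $j\ge0$.

Write $z=\sum z_\nu e_\nu$ and give $z_\nu$ weight $d_\nu$. By \eqref{delta}, $z_\nu\circ\delta$ is the sum of $f(\lambda_\nu)z_\nu$ and of monomials of degree at least $2$ and weight at most $d_\nu$. So composition with $\delta$ preserves the finite dimensional space of polynomials of weight at most $n$. It is triangular for the filtration by degree, and its eigenvalues are products of the $f(\lambda_\nu)$. For a suitable power $q$ of $p$, its $q$-th power is diagonalizable. Let $\Lambda$ be the set of eigenvalues of this power. It is non-resonant by \eqref{nonres}, and every sequence $k\mapsto\delta^{qk}(y)$ is exponential with exponents in $\Lambda$.

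We claim that a fixed point $y$ of $\delta^q$ lies in $C=C_{1+J}(a)$. Note that $\delta(vc)=\delta(v)c$ for $c\in C$. Suppose that $y=(1+z)c$ with $z\in J^i$ and $c\in C$. By \eqref{delta}, $f(\tau)^qz\equiv z$ modulo $J^{i+1}$. By \eqref{nonres}, $z$ is then congruent modulo $J^{i+1}$ to a vector fixed by $\tau$, so $y\in(1+J^{i+1})C$. The claim follows by induction on $i$.

Now let $g\in G$, and let $a_1\in A$ be congruent to $a^g$ modulo $U$. Then $ga_1g^{-1}$ is a semisimple element of $aU$. By Lemma \ref{semisimple} it equals $y_0ay_0^{-1}$ for some $y_0\in1+J$. For $y\in Uy_0$ we have $yay^{-1}\in aU$, so $a^jya^{-j}y^{-1}\in U$. Thus $\delta$ maps $Uy_0$ into itself. Put
\[
y(k)=\delta^{qk}(y_0),\qquad \hat g(k)=y(k)y_0^{-1}g\in Ug.
\]
Applying $\eps$ to the polynomial identity $y(k+1)=\delta^q(y(k))$ shows that $\eps(y)\in1+J$ is fixed by $\delta^q$. So $\eps(y)$ commutes with $a$, and $h=\eps(\hat g)=\eps(y)y_0^{-1}g$ satisfies $a^h=a_1$.

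Finally, each $c\in A$ is a polynomial in $a$, so $c^h$ is diagonal. As $c^h\in c^g(1+J)$, we get $c^h=\pi(c^g)$. By Lemma \ref{torus}(1), $h$ normalizes $A$.
\end{proof}

\begin{proposition}\label{solvable-case}
The group $G$ is verbally elliptic.
\end{proposition}

\begin{proof}
Let $w$ be a word in $m$ variables and $W=\overline{w(G)}$. Operations on $m$-tuples are performed coordinatewise. Put $N=[G_0,a]$, and choose a finite set $T$ with $G=TAN$. Consider the two families of sequences
\begin{align*}
\CY_1&=\{k\mapsto w(\gamma\,x^{a^k}):\ \gamma\in G^m,\ x\in G_0^m\},\\
\CY_2&=\{k\mapsto w(\hat g(k)\,c):\ g\in T^m,\ c\in A^m\},
\end{align*}
where the powers of sets are Cartesian. Each family has exponents in one finite set. For $\CY_2$ this set lies in the monoid generated by $\Lambda$, because inversion is polynomial on each coset of $U$; so it is non-resonant. Every sequence in either family, and every conjugate of it by an element of $G$, has the form $w(\gamma u(k))$ with $\gamma\in G^m$, $u(k)\in U^m$ and $u(0)=1$. So Proposition \ref{finiteness} applies. Let $M_1,M_2\le U$ be the resulting normal subgroups, and put $M=M_1M_2$.

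By Proposition \ref{finiteness}(1), $M$ lies in the closed subgroup generated by the images of finitely many polynomial maps
\[
U^m\to U,\qquad u\mapsto w(\gamma)^{-1}w(\gamma u).
\]
By Lemma \ref{torus}(3), we may apply Proposition \ref{bounded} to $U^m$, embedded block diagonally. Hence $M$ is $w$-bounded.

Next we show that $W/M$ has finite rank. The tuples $u$ such that $w(\gamma u)\equiv w(\gamma)$ modulo $M_1$ for all $\gamma\in G^m$ form a closed subgroup. It contains $x^{-1}x^a$ for all $x\in G_0^m$, so it contains $N^m$. As $G=TAN$, the group $W/M$ is generated by the elements $y(0)$, $y\in\CY_2$.

Let $D$ be the closed group generated by $A$ and the $\eps(\hat g)$, $g\in T$. It contains $\eps(\CY_2)$ and is finitely generated. It is compact, by Proposition \ref{finiteness}(2) applied to the $\hat g$ and the constant sequences in $A$. Moreover, $D$ normalizes $A$ and lies in $G(1+J)$. An element of the open subgroup $D\cap G_0(1+J)$ is upper triangular and conjugates $a$ to a diagonal matrix, so it commutes with $a$. By \eqref{centralizer}, $D$ is virtually nilpotent, and hence of finite rank. By Proposition \ref{finiteness}(2), $W/M$ has finite rank.

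It follows that $(W\cap U)/M$ is finite. As $M$ is $w$-bounded, so is $w(G)\cap U$. The group $G/U$ is virtually a finitely generated $\Zp$-module, so $w$ has finite width in it by Fact \ref{jaikin}. Hence $w$ has finite width in $G$.
\end{proof}

\section{Compact linear groups}\label{general}

In this section we reduce Theorem \ref{A} to Proposition \ref{solvable-case}, and then show that its hypotheses are needed.

\begin{lemma}\label{coinvariants}
Let a pro-$p$ group $H$ act continuously and linearly on a finite dimensional $F$-space $V$, with no trivial composition factor over the algebraic closure of $F$. If $L\le V$ is a compact $H$-invariant subgroup, then $L/[L,H]$ is finite.
\end{lemma}

\begin{proof}
Enlarging $F$ and filtering $L$ by a composition series of $V$, we may assume that $V$ is absolutely irreducible. Let $\mathfrak a\subseteq\End(V)$ be the image of the augmentation ideal of $\Fp[H]$. By Burnside's theorem its $F$-span is a non-zero ideal of $\End(V)$, so it is $\End(V)$.

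By \cite{Raz}, there is a multilinear polynomial with integer coefficients whose values on $\End(V)$ are scalars, not all zero. So $\mathfrak a$ contains a non-zero scalar $z$. Since $H$ is pro-$p$, $\mathfrak a$ acts nilpotently on the reduction of an invariant lattice, and so $z\in\m$. Now $zL\subseteq[L,H]$, and Lemma \ref{lattice} applies.
\end{proof}

Let $G\le\GL_n(F)$ be compact and finitely generated, and let $S$ be as in Fact \ref{pink}. We may assume that the intersection of $S$ with some open normal subgroup of $G$ is upper triangular. The group $G$ permutes the diagonal characters of this intersection. Hence there is an open normal pro-$p$ subgroup $G_1$ such that
\begin{equation}\label{setup}
S_1=S\cap G_1\text{ is upper triangular, and }[S_1,G_1]\le U:=S_1\cap\UT_n(F).
\end{equation}

\begin{lemma}\label{derived}
Let $H_0\le G_1$ be a closed normal subgroup of $G$ such that $G/H_0$ satisfies a non-trivial law, and put $H_{j+1}=H_j'$. Then $H_j/H_{j+1}$ is finite for all large $j$.
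\end{lemma}

\begin{proof}
Enlarging $F$, refine the filtration of $J(U)$ by its powers to a filtration $(J_i)$ whose factors are absolutely irreducible $G_1$-modules. The groups $S_1$ and $U\cap(1+J_i)$ form a finite series of closed normal subgroups of $G_1$, ending in $1$. We prove the assertion modulo each term in turn.

Every $G/H_j$ satisfies a law, so every $H_jS_1$ is open by Corollary \ref{law}. Thus the assertion holds modulo $S_1$. For the inductive step we work modulo the next term, keeping the notation $H_j$ for the images. We then have an abelian normal subgroup $L$, and the assertion is known modulo $L$.

Suppose that $H_j$ centralizes $L$ for large $j$. This is the case for $L=S_1/U$. For large $j$, the subgroup $H_{j+2}(H_j\cap L)$ has finite index in $H_j$, so the centre of $H_j/H_{j+2}$ has finite index. By Schur's theorem, $H_{j+1}/H_{j+2}$ is finite.

Otherwise $L$ is a compact subgroup of an absolutely irreducible $G_1$-module $V$ on which no $H_j$ acts trivially. By Clifford's theorem, $V$ has no trivial composition factor as an $H_j$-module. By Lemma \ref{coinvariants}, $[H_j\cap L,H_j]$ has finite index in $H_j\cap L$. So again $H_j/H_{j+1}$ is finite for large $j$.
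\end{proof}

\begin{theorem}\label{linear}
Every finitely generated compact subgroup $G$ of $\GL_n(F)$ is verbally elliptic.
\end{theorem}

\begin{proof}
Let $w$ be a non-trivial word, and apply Lemma \ref{derived} to $H_0=\overline{w(G)}\cap G_1$. For some $j$ the pro-$p$ group $H_j$ has finite abelianization, so it is finitely generated. As $G_1$ is open, $w(G)\cap H_0$ is dense in $H_0$. Taking commutators, we see that $w(G)\cap H_j$ is dense in $H_j$. So $H_j$ is generated by finitely many elements of $w(G)$, and $N=H_{j+1}$ is $w$-bounded by Fact \ref{serre}.

It remains to treat $G/N$. The group $Q=G/SN$ is finite by Corollary \ref{law}. The Kaloujnine--Krasner embedding identifies $G/N$ with a closed subgroup of the wreath product $(S/(S\cap N))\wr Q$. The latter is a quotient of $S\wr Q$, a compact virtually solvable subgroup of $\GL_{n|Q|}(F)$. Lifting a finite generating set of $G/N$, we obtain a finitely generated closed subgroup of $S\wr Q$ that maps onto $G/N$. It is verbally elliptic by Proposition \ref{solvable-case}, and hence so is $G/N$.
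\end{proof}

The negative half of the next statement is a variant of Roman'kov's example \cite{Rom}.

\begin{corollary}\label{krull}
Let $R$ be a pro-$p$ domain. If $\dim R\le1$, every finitely generated closed subgroup of $\GL_n(R)$ is verbally elliptic. If $\dim R\ge2$, the word $w=[[x_1,x_2],[x_3,x_4]]$ has infinite width in some $2$-generator closed subgroup of $\GL_3(R)$.
\end{corollary}

\begin{proof}
If $\dim R\le1$, then $R$ is a compact subring of a local field. We conclude by Theorem \ref{linear} in characteristic $p$, and by Fact \ref{jaikin} in characteristic $0$.

Let $\dim R\ge2$. We claim that $R$ contains a power series ring $P[[s,t]]$ as a closed subring, where $P$ is $\Fp$ or $\Zp$. In characteristic $p$ this follows from Cohen's structure theorem. In characteristic $0$ that theorem gives $\Zp[[x]]\subseteq R$. Take $s=px$ and $t=p\,h(x)$, where the reduction of $h$ is transcendental over $\Fp(x)$. Considering leading forms for the $(p,s,t)$-adic filtration shows that $\Zp[[s,t]]\to\Zp[[x]]$ is injective.

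Let $G$ be generated by $a=\diag(1,1+s,(1+s)(1+t))$ and $u=1+E_{12}+E_{23}$. The unitriangular elements of $G$ form the closed normal closure of $u$. Their superdiagonals are the pairs $(f(s),f(t))$ with $f\in P[[X]]$. Taking the commutator with $a$ multiplies $f$ by $X$. Hence every value of $w$ has the form
\[
1+\big(f(s)g(t)-g(s)f(t)\big)E_{13},
\]
and all $f,g\in XP[[X]]$ occur. So in a product of $r$ values or their inverses, the array of coefficients of the corner entry has rank at most $2r$. The pairs $(f,g)=(X^{2i-1},X^{2i})$, $1\le i\le r+1$, give an element of $w(G)$ for which this rank is $2r+2$.
\end{proof}

\begin{example}
Finite generation cannot be omitted from Theorem \ref{linear}. Let $X$ and $Y$ be the closed additive subgroups of $\Fp[[t]]$ generated by the $t^{4^i}$ and by the $t^{2\cdot4^j}$, respectively. Consider the matrices in $\UT_3(\Fp[[t]])$ with superdiagonal in $X\times Y$. The exponents $4^i+2\cdot4^j$ are pairwise distinct, so the corner entry of a commutator is described by an array, indexed by $(i,j)$, of rank at most $2$. Every finitely supported array comes from the abstract derived subgroup. So the commutator word has infinite width.
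\end{example}

\section{Compact analytic groups}\label{analytic-section}

In this section we prove Theorem \ref{C}. An $R$-\emph{standard} group, for a pro-$p$ domain $R$, is the set of $d$-tuples from a power of the maximal ideal, with multiplication given by a formal group law over $R$. Every $F$-analytic group has an open subgroup which is standard over the valuation ring $\mathcal O$ of $F$; see \cite[Part II, Chapter IV]{Ser} or \cite[Chapter 13]{DDMS}.

\begin{lemma}\label{characters}
Let $G$ be a finitely generated $F$-analytic pro-$p$ group and $F_1/F$ a finite extension. Then every $F$-analytic homomorphism $\chi:G\to F_1^\times$ is trivial.
\end{lemma}

\begin{proof}
Let $\m_1$ be the maximal ideal for $F_1$. The image of $\chi$ lies in the torsion-free group $1+\m_1$, so it suffices to show that $\chi$ is locally constant. If $G$ has $r$ generators, then $\chi$ takes at most $(pk)^r$ values modulo $\m_1^k$, since $(1+\m_1)/(1+\m_1^k)$ has exponent at most $pk$.

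If $\chi$ is not locally constant, its restriction to some line in a chart is a non-constant power series. Write this series as $\theta(x^q)$, with $q$ a power of $p$ and $\theta'\ne0$. Near a point $x_0$ with $\theta'(x_0^q)\ne0$ we have $|\theta(x^q)-\theta(y^q)|=c|x-y|^q$ for a constant $c>0$. So the number of values modulo $\m_1^k$ grows exponentially with $k$, a contradiction.
\end{proof}

\begin{proposition}\label{analytic}
Every finitely generated compact $F$-analytic group $\Gamma$ is verbally elliptic.
\end{proposition}

\begin{proof}
Let $w$ be a non-trivial word, $W=\overline{w(\Gamma)}$, and $\Gamma_0$ an open standard subgroup. We use the known linearization of $\Gamma_0$ modulo its centre (see \cite{Jai02}), whose proof we recall. Conjugation is given by a tuple $C(X,Y)$ of power series over $\mathcal O$. It defines analytic representations $\rho_k$ of $\Gamma_0$ on $F[[X]]/(X)^k$. The kernel of $\rho_k$ is the zero set of the coefficients of $C(X,Y)-X$ in $X$-degree less than $k$. Since $\mathcal O[[Y]]$ is Noetherian, $\rho=\rho_k$ has kernel $Z(\Gamma_0)$ for large $k$.

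Let $G=\rho(\Gamma_0)$ and use the notation of \eqref{setup}. Over a finite extension of $F$, let $V$ be an absolutely irreducible composition factor of the representation of $G_1$. Then $U$ acts trivially on $V$, so $S_1$ acts by scalars. By Lemma \ref{characters} the determinant of $V$ is trivial on $G_1$. These scalars are therefore roots of unity in a pro-$p$ group, so they are trivial. Thus $S_1=U$. By Corollary \ref{law}, an open subgroup of $G/\rho(W\cap\Gamma_0)$ is a quotient of $U$. It is finitely generated, nilpotent and of finite exponent, hence finite. So $(W\cap\Gamma_0)Z(\Gamma_0)$ is open in $\Gamma$.

Let $\Gamma_1$ be the normal core of $\Gamma_0$. Then $K=(W\cap\Gamma_1)Z(\Gamma_1)$ is an open normal pro-$p$ subgroup of $\Gamma$. Modulo $Z(\Gamma_1)$ it is generated by finitely many elements of $w(\Gamma)\cap\Gamma_1$. If $P$ is the closed subgroup they generate, then $K'=P'$ is $w$-bounded by Fact \ref{serre}. The group $\Gamma/K'$ is virtually a finitely generated $\Zp$-module, so Fact \ref{jaikin} completes the proof.
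\end{proof}

The counterexample rests on the fact that in characteristic $p$ one power series can encode infinitely many.

\begin{proposition}\label{counterexample}
Let $R$ be an infinite pro-$p$ domain of characteristic $p$. There is an $R$-standard group of dimension $2$, nilpotent of class $2$, in which the commutator word has infinite width.
\end{proposition}

\begin{proof}
Let $\mathfrak n$ be the maximal ideal of $R$. The fraction field $K$ of $R$ has a discrete valuation, so it is imperfect, and it is generated by $\mathfrak n$. Choose $t\in\mathfrak n\setminus K^p$. For a sequence $c=(c_j)_{j\ge1}$ in $R$ put
\[
\Theta(c)=\sum_{j\ge1}t^{p^{j-1}}c_j^{\,p^j}.
\]
The map $\Theta$ is additive. It is also injective: if $c_j$ is the first non-zero term, then $\Theta(c)=(tc_j^p+b^p)^{p^{j-1}}$ for some $b\in R$, and this is non-zero since $t\notin K^p$.

The power series $\beta(X,Y)=\sum_{j\ge1}t^{p^{j-1}}(XY^{p^j})^{p^j}$ is additive in each variable. So
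\[
(x,z)(y,z')=(x+y,\ z+z'+\beta(x,y))
\]
defines a standard group on $\mathfrak n\times\mathfrak n$. The products of $r$ commutators in this group are the elements $(0,\Theta(c))$ with
\[
c_j=\sum_{i=1}^r\big(x_iy_i^{p^j}-y_ix_i^{p^j}\big),\qquad x_i,y_i\in\mathfrak n.
\]
Such an element determines $c$, and hence the matrix over the perfect closure of $K$ with entries
\[
c_{j+l}^{\,p^{-l}}=\sum_{i=1}^r\big(x_i^{p^{-l}}y_i^{p^j}-y_i^{p^{-l}}x_i^{p^j}\big)\qquad(j\ge1,\ l\ge0).
\]
This matrix has rank at most $2r$. If the $2r$ elements $x_i,y_i$ are linearly independent over $\Fp$, its initial $2r\times2r$ block is, up to signs and the order of rows, a product of two invertible Moore matrices. The rank is then $2r$, and the element is not a product of fewer than $r$ commutators. As $\mathfrak n$ is infinite, this happens for every $r$.
\end{proof}

For $R=\mathcal O$ this is a compact $F$-analytic group whose abstract derived subgroup is not closed.

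\begin{question}
Let $R$ be a pro-$p$ domain of Krull dimension at least $2$. Is every finitely generated compact $R$-analytic group verbally elliptic? By Corollary \ref{krull}, linearity over $R$ does not suffice to prove this.
\end{question}

\begin{thebibliography}{99}

\bibitem{BM}
M.~Bre\v sar and C.~Mart\'inez.
\newblock Waring problems across algebra.
\newblock arXiv:2603.07033, 2026.

\bibitem{CS}
P.-E. Caprace and T.~Stulemeijer.
\newblock Totally disconnected locally compact groups with a linear open subgroup.
\newblock arXiv:1409.8184, 2014.

\bibitem{DDMS}
J.~D. Dixon, M.~P.~F. du~Sautoy, A.~Mann, and D.~Segal.
\newblock {\em Analytic pro-$p$ groups}.
\newblock Cambridge University Press, second edition, 1999.

\bibitem{Jai02}
A.~Jaikin-Zapirain.
\newblock On linear just infinite pro-$p$ groups.
\newblock {\em J. Algebra}, 255:392--404, 2002.

\bibitem{Jai}
A.~Jaikin-Zapirain.
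\newblock On the verbal width of finitely generated pro-$p$ groups.
\newblock {\em Rev. Mat. Iberoam.}, 24(2):617--630, 2008.

\bibitem{Mer}
Yu.~I. Merzlyakov.
\newblock Algebraic linear groups as full groups of automorphisms and closure of their verbal subgroups.
\newblock {\em Algebra i Logika}, 6(1):83--94, 1967.

\bibitem{NS}
N.~Nikolov and D.~Segal.
\newblock On finitely generated profinite groups, I: strong completeness and uniform bounds.
\newblock {\em Ann. of Math. (2)}, 165:171--238, 2007.

\bibitem{Pink}
R.~Pink.
\newblock Compact subgroups of linear algebraic groups.
\newblock {\em J. Algebra}, 206:438--504, 1998.

\bibitem{Raz}
Yu.~P. Razmyslov.
\newblock On a problem of Kaplansky.
\newblock {\em Math. USSR Izv.}, 7:479--496, 1973.

\bibitem{Riehm}
C.~Riehm.
\newblock The congruence subgroup problem over local fields.
\newblock {\em Amer. J. Math.}, 92:771--778, 1970.

\bibitem{Rom}
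V.~A. Roman'kov.
\newblock Width of verbal subgroups in solvable groups.
\newblock {\em Algebra and Logic}, 21:41--49, 1982.

\bibitem{Seg}
D.~Segal.
\newblock {\em Words: notes on verbal width in groups}.
\newblock London Math. Soc. Lecture Note Series 361. Cambridge University Press, 2009.

\bibitem{Ser}
J.-P. Serre.
\newblock {\em Lie algebras and Lie groups}.
\newblock Lecture Notes in Mathematics 1500. Springer, 1992.

\bibitem{Zoz}
A.~Zozaya.
\newblock Conciseness in compact $R$-analytic groups.
\newblock arXiv:2202.01266, 2022.

\end{thebibliography}
\end{document}
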